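# The Burr–Erdős problem on cycles modulo $k$ for large $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c_{\ell,k}$ be the supremum of $e(G)/|G|$ over graphs with no cycle of length $\ell$ modulo $k$, where $3\le \ell\le k+2$. For every large $k$ we determine $c_{\ell,k}$ exactly for all but $O(\sqrt k)$ residues. It equals $(k+\ell)/2-1$ when $k$ and $\ell$ are odd. It equals $(\ell-1)/2$ when $\ell$ is even and $\ell\ge(1+o(1))\sqrt{2k}$, and this threshold is sharp. For all even $\ell\ge C\log k$ we obtain $c_{\ell,k}=(\ell-1)/2+O(\log k/\ell)$. The main new tool converts paths into cycles of consecutive even lengths with almost no loss of density.

## 1. Introduction

Let $c_{\ell,k}$ be the supremum of $e(G)/|G|$ over graphs with no cycle of length congruent to $\ell$ modulo $k$. Gluing copies of a graph at one vertex shows that it is also the supremum of $e(G)/(|G|-1)$. Burr and Erdős [8] conjectured, and Bollobás [3] proved, that $c_{\ell,k}$ is finite unless $k$ is even and $\ell$ is odd. Erdős asked for its value. The best previous results are as follows.

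* Sudakov and Verstraëte [15] showed that, for $3\le\ell<k$, it is within an absolute constant factor of $\mathrm{ex}(k,C_\ell)/k$.
* All values with $k\le4$ are known; see [1] for a list. For example, $c_{0,4}=19/12$ [11]. Chu, Park and Ryu [6] solved the 2-connected version of that case.
* Bai, Grzesik, Li and Prorok [1] proved $c_{0,k}=k-1$ and $c_{2,k}=k$ for odd $k$. They conjectured the answer for residue $1$ and for the odd residues $3\le \ell<k$.
* Chen, Liu, Wang, Wei and Yang [5] proved $c_{0,k}=(k-1)/2$ and $c_{2,k}=(k+1)/2$ for large even $k$.

To our knowledge, for each $k\ge5$ the value was known for at most two residues.

We represent a residue class by the shortest cycle length in it, so that $3\le\ell\le k+2$. The residues $0,1,2$ become $k,k+1,k+2$.

**Theorem 1.** There is an absolute constant $C$ such that, for every $\varepsilon>0$, the following hold for all sufficiently large $k$ and all $3\le \ell\le k+2$.

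**(a)** If $k$ and $\ell$ are odd, then $c_{\ell,k}=\frac{k+\ell}2-1$.

**(b)** Let $\ell$ be even. If $\ell\ge(1+\varepsilon)\sqrt{2k}$, then $c_{\ell,k}=\frac{\ell-1}2$. In this range, an $n$-vertex graph with no cycle of length $\ell$ modulo $k$ has exactly $\frac{\ell-1}2(n-1)$ edges only if it is connected and all its blocks are copies of $K_{\ell-1}$. If instead $\ell\le\sqrt{2k}$, then $c_{\ell,k}>\frac{\ell-1}2$.

**(c)** If $\ell$ is even and $\ell\ge C\log k$, then
$$0\le c_{\ell,k}-\frac{\ell-1}2\le \frac{C\log k}{\ell}.$$
The upper bound has the right order of magnitude when $\ell\le k^{1/3}$.

**(d)** If $k$ and $\ell$ are even, then $\pi\le c_{\ell,k}\le(1+\varepsilon)\pi$, where $\pi$ is the supremum of $e(G)/|G|$ over $C_\ell$-free graphs with no path of length $k$.

The cases $\ell\in\{k,k+2\}$ of (a) and (b) are due to [1, 5]. For large odd $k$, the case $\ell=k+1$ of (b) proves Conjecture 1.13 of [1]. Part (a) confirms the constant predicted by their Conjecture 1.15, although we do not determine the additive term in that conjecture. Parts (a)–(c) leave only the even $\ell<C\log k$ without a numerical estimate. By [15], that range contains the open problem of finding the order of magnitude of the Turán number of a fixed even cycle.

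Theorem 1 follows from two results that do not mention residues. Call a graph **$(t,\kappa)$-free** if it has no $C_{2t}$ and does not have $\kappa$ consecutive even cycle lengths.

**Theorem 2.** There are absolute constants $\delta,C>0$ such that the following holds for large $t$. Let $t\le\kappa\le e^{\delta t}$, and let $G$ be a $(t,\kappa)$-free graph on $n$ vertices.

**(a)** If $G$ is $C_\ell$-free for some $3\le\ell\le 3t/2$, then $e(G)\le(t-1)(n-1)$.

**(b)** In all cases, $e(G)\le\left(t-\frac12+\frac{C\log\kappa}t\right)(n-1)$.

**(c)** Suppose that $0<\varepsilon<1$, $t\ge t_0(\varepsilon)$, $\kappa=2t^2$, and $G$ does not have $(2-\varepsilon)t^2$ consecutive cycle lengths. Then $e(G)\le(t-\frac12)(n-1)$. Equality holds only if $G$ is connected and all its blocks are copies of $K_{2t-1}$.

We regard $K_1$ as having no blocks. Part (c) gives $\mathrm{ex}(n,C_{2t})\le(t-\frac12)(n-1)$ for $n\le(2-\varepsilon)t^2$. An example below shows that this bound fails at $n=2t^2+2t-4$.

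**Theorem 3.** For every $\varepsilon>0$ there is $C=C(\varepsilon)$ such that every graph $G$ on $n\ge2$ vertices has a spanning subgraph $H$ with $e(H)\ge(1-\varepsilon)e(G)-Cn$ and the following property. If $H$ has a path of length $2q\ge2$, then $G$ has cycles of lengths $a,a+2,\dots,a+2q$ for some even $a\le C\log n$.

### Deduction of Theorem 1

Let $G$ have no cycle of length $\ell$ modulo $k$, where this class contains even numbers. Then $G$ has neither $k$ consecutive cycle lengths nor $k$ consecutive even cycle lengths.

For (a), put $2t=k+\ell$ and $\kappa=k+1$. Since $\ell\le t+1$, Theorem 2(a) gives the upper bound. The graphs $K_{t-1,n-t+1}$ give the lower bound.

For (b) and (c), put $2t=\ell$. The upper bounds follow from Theorem 2(c), and from Theorem 2(b) with $\kappa=k$. The graph $K_{\ell-1}$ shows that $c_{\ell,k}\ge(\ell-1)/2$.

For the strict inequality in (b), arrange $t+2$ copies of $K_{2t-1}$ in a ring, with consecutive copies sharing one vertex and all other pairs disjoint. In $t-1$ of the copies, delete the edge between the two shared vertices. The resulting graph has $n=2t^2+2t-4$ vertices and $(t-\frac12)(n-1)+\frac12$ edges. Every cycle has length at most $2t-1$ or in $[2t+1,n]$. If $k\ge2t^2$, none of these lengths is $2t$ modulo $k$.

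For the sharpness of (c), take a cubic graph of girth at least $g=\lfloor\frac14\log_2k\rfloor$ on $N=O(k^{1/4})$ vertices [10]. Replace each edge by a chain of $L=\lceil(\ell+1)/g\rceil$ copies of $K_{\ell-1}$. The resulting graph has $n=\frac32NL(\ell-2)-\frac N2\le k$ vertices and no $C_\ell$. Its number of edges is $\frac{\ell-1}2(n+\frac N2)\ge(\frac{\ell-1}2+\frac1{6L})n$.

For (d), a graph with no path of length $k$ has no cycle longer than $k$, so $\pi\le c_{\ell,k}$. Conversely, the subgraph of $G$ given by Theorem 3 has no path of length $k$. Hence $(1-\varepsilon')c_{\ell,k}\le\pi+C(\varepsilon')$ for every $\varepsilon'>0$. Finally, $\pi\ge \mathrm{ex}(k,C_\ell)/k\to\infty$ uniformly in $\ell$: use disjoint cliques for large $\ell$ and graphs of large girth for bounded $\ell$. ∎

### Classical tools

Besides the theorems of Hall and Menger, we use the following.

* **Erdős–Gallai [9].** An $n$-vertex graph with no path of length $L$ has at most $(L-1)n/2$ edges. A graph of average degree $d\ge2$ has a cycle of length at least $d$.
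* **Kopylov [12].** Let $t\ge3$. A 2-connected graph on $m\ge2t$ vertices with no cycle of length at least $2t$ has at most
$$\max\left\{\tbinom{2t-2}2+2(m-2t+2),\ \tbinom{t+1}2+(t-1)(m-t-1)\right\}\le(t-1)(m-1)$$
edges.
* **Williamson [17].** In a graph on $m\ge4$ vertices with minimum degree at least $m/2+1$, any two vertices are joined by paths of all lengths $2,\dots,m-1$.

## 2. From paths to cycles

Closing paths through a shallow tree is an idea from [4, 16]. We build the trees on a small random set of vertices, using the exponential shifts of Miller, Peng and Xu [13]. The sampling step is similar in spirit to an argument for fault-tolerant spanners [2].

**Lemma 4.** For every $0<\varepsilon<1$ there is $C$ such that every graph $G$ on $n\ge2$ vertices has a bipartite subgraph $B$, with vertex set $R$, and a spanning subgraph $H$ satisfying the following.

1. The vertices of $R$ are isolated in $H$, and $e(H)\ge(1-\varepsilon)e(G)-Cn$.
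2. For each non-isolated vertex $u$ of $H$ and each $i\in\mathbb Z_2$, there is a path $W_{u,i}$ in $G$ from $u$ to a vertex $\rho(u,i)\in R$. It satisfies $W_{u,i}-u\subseteq B$, and its length $f(u,i)$ is at most $C\log n$.
3. For all $uv\in E(H)$ and $i\in\mathbb Z_2$,
$$\rho(u,i)=\rho(v,i+1)\quad\text{and}\quad |f(u,i)-f(v,i+1)|=1.\tag{1}$$

*Proof.* Put $p=\varepsilon/10$. Independently give each vertex $z$ a colour $\chi(z)\in\{0,1,*\}$, with probabilities $p,p,1-2p$, and an exponential random variable $\xi_z$ of rate $p$. Let $R$ be the set of vertices coloured $0$ or $1$. Let $B$ be the graph on $R$ formed by the edges of $G$ between these two colours.

A path $u=x_0,x_1,\dots,x_m$, with $m\ge0$, is *$(u,i)$-admissible* if $\chi(x_j)=i+j\pmod 2$ for all $j\ge1$. Its *score* is $\xi_{x_m}-m$. Let $W_{u,i}$ be an admissible path of maximum score, with ties broken by a fixed rule. Almost surely its last vertex $\rho(u,i)$ and its length $f(u,i)$ do not depend on the tie-breaking. Comparison with the trivial path gives $f(u,i)\le\max_z\xi_z$.

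First consider $u\in R$ with $i=\chi(u)$, and write simply $\rho(u)$ and $f(u)$. The admissible paths are then the paths of $B$ starting at $u$. If $f(u)>0$, call the second vertex $w$ of $W_{u,i}$ the *parent* of $u$. Optimality gives $\rho(w)=\rho(u)$ and $f(w)=f(u)-1$. Thus following parents gives a shortest path in $B$ from $u$ to $\rho(u)$.

Call $uv\in E(B)$ *bad* if $\rho(u)\ne\rho(v)$ or if one end is the parent of the other. Condition on $\chi$ and fix $uv\in E(B)$. If the largest of the numbers $\xi_z-\mathrm{dist}_B(u,z)$ exceeds all the others by more than $2$, then $\rho(u)=\rho(v)$. For every real $a$ we have $\Pr(\xi_z>a+2)\ge e^{-2p}\Pr(\xi_z>a)$. Conditioning on the other variables and summing over $z$ shows that such a gap occurs with probability at least $e^{-2p}\ge1-2p$. There are at most $|R|$ parent edges, so
$$\mathbb E(\text{number of bad edges})\le 2p\cdot2p^2e(G)+2pn.\tag{2}$$

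Suppose that $uv\in E(B)$ is not bad and that $\chi(u)=i$. Then (1) holds, since $B$ is bipartite. The parent path from $u$ avoids $v$, because a shortest path from $u$ could contain $v$ only as its second vertex. Likewise the parent path from $v$ avoids $u$.

Now recolour both $u$ and $v$ with $*$. This creates no new $(u,i)$-admissible or $(v,i+1)$-admissible paths, and both parent paths remain admissible. Hence (1) still holds.

This recolouring maps the distribution conditioned on $(\chi(u),\chi(v))=(i,i+1)$ to the distribution conditioned on $(*,*)$. Therefore, for every $uv\in E(G)$,
$$\Pr\bigl(u,v\notin R\text{ and (1) fails for some }i\bigr)\le p^{-2}\Pr(uv\text{ is a bad edge of }B).$$
By (2), these probabilities sum to at most $4p\,e(G)+2n/p$.

Let $H$ consist of the edges outside $R$ that satisfy (1) for both $i$. For such an edge, the common vertex in (1) lies in $(R\cup\{u\})\cap(R\cup\{v\})=R$. If $\max_z\xi_z>p^{-1}\log(n/p)$, which has probability at most $p$, let $H$ have no edges instead. An edge meets $R$ with probability at most $4p$, so
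$$\mathbb E\,e(H)\ge(1-9p)e(G)-2n/p.$$
Some outcome therefore has all the required properties. ∎

*Proof of Theorem 3.* Apply Lemma 4 with $\varepsilon/2$ to $G$, and mark the resulting objects with primes. Apply it again to $H'$ to obtain $B,R,H,W,\rho,f$. Then $H$ has the required number of edges.

Let $u_0\dots u_{2q}$ be a path in $H$. After reversing it if necessary, assume $f(u_{2q},0)\ge f(u_0,0)$. By (1), the paths $W_{u_j,j}$ all end at the same vertex $z\in R$.

The path $W_{u_0,0}$ lies in $H'$. Let $m\ge1$ be its length. Applying the primed version of (1) along it gives
$$\rho'(u_0,0)=\rho'(z,m),\qquad f'(u_0,0)+f'(z,m)\equiv m\pmod 2.$$
So $W'_{u_0,0}$ and $W'_{z,m}$ form a $u_0$–$z$ walk whose interior is a walk in the bipartite graph $B'$. Shortening this interior to a path preserves its parity. We obtain a $u_0$–$z$ path $S$ with nonempty interior in $R'$, of length $h=O(\log n)$, where $h\equiv m\pmod2$.

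For each $j$, the paths $u_0\dots u_j$, $W_{u_j,j}$ and $S$ form a cycle. Indeed, the first avoids $R\cup R'$, and $W_{u_j,j}-u_j$ lies in $R\setminus R'$. The length of this cycle is $h+j+f(u_j,j)$. For $j=0$ this is even and $O(\log n)$. It increases by $0$ or $2$ at each step, and by at least $2q$ in total. ∎

## 3. Three lemmas

From now on, $\delta$ is a sufficiently small absolute constant, $t$ is sufficiently large, and $t\le\kappa\le e^{\delta t}$. Put $s=\lfloor t/100\rfloor$.

A **core** is a nonempty graph with at most $2t$ vertices and minimum degree at least $2t-s$. Williamson's theorem applies to a core, even after any $t$ of its vertices are deleted. In particular, a core $Q$ has cycles of all lengths $3,\dots,|Q|$. So a core in a $C_{2t}$-free graph satisfies $2t-s<|Q|<2t$.

**Lemma 5.** Fix $0<\alpha<1$, and let $\delta$ be small and $t$ large in terms of $\alpha$. Every $(t,\kappa)$-free graph $G$ on $n$ vertices has a spanning subgraph $H$ with no path of length $2\kappa$, and connected subgraphs $H_j\subseteq H$ with no path of length $2t$, such that the $H_j$ cover $V(G)$ and
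$$\sum_j|H_j|\le(1+\alpha)n,\qquad \sum_je(H_j)\ge(1-\alpha)e(G)-\alpha tn.$$

*Proof.* Take $H$ from Theorem 3 with $\varepsilon=\alpha/2$. It has no path of length $2\kappa$. Put $M=\lceil2\kappa/\alpha\rceil$. We first cover the vertices and edges of $H$ by subgraphs of order at most $3M$ and total order at most $(1+\alpha)n$.

If $|H|\le2M$, use $H$ itself. Otherwise take a depth-first search forest, add a virtual common root, and choose a lowest vertex $v$ with at least $M$ proper descendants. Some union $X$ of subtrees rooted at children of $v$ satisfies $M\le|X|\le2M$. All neighbours of $X$ outside $X$ lie on the path from the root to $v$, so there are at most $2\kappa\le\alpha|X|$ of them. Use $H[X\cup N_H(X)]$ and continue with $H-X$.

Now apply Theorem 3 to each covering subgraph with at least two vertices. Since $C\log(3M)\le2t$ and $G$ has no $C_{2t}$, the resulting spanning subgraphs have no path of length $2t$. Let the $H_j$ be their components, together with any one-vertex covering subgraph. In total they have at least $(1-\alpha)e(G)-3Cn$ edges. ∎

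Taking $\alpha=1/10$ and using the Erdős–Gallai theorem gives
$$e(G)\le2t|G|\quad\text{for every }(t,\kappa)\text{-free graph }G.\tag{3}$$

**Lemma 6.** For every $0<\gamma<1$ there is $\beta>0$ such that the following holds for large $t$. Let $F$ be a connected $m$-vertex graph with no core, no path of length $2t$, and $e(F)\ge(1-\beta)tm$. Then $m\ge t/\gamma$, and there is a set $A$ of at most $t-1$ vertices such that all but at most $\gamma m$ vertices have at least $(1-\gamma)t$ neighbours in $A$.

*Proof.* Let $L=x_1\dots x_p$ be a longest path. Then $2(1-\beta)t\le p\le2t$. Write $d_L(v)$ for the number of neighbours of $v$ on $L$.

Suppose that $v$ starts a $q$-vertex path in $F-L$ and has a neighbour on $L$. Its neighbours on $L$ are pairwise nonconsecutive and avoid the first $q$ and last $q$ vertices. Thus $d_L(v)\le t-q$.

Let $D$ be a component of $F-L$, of average degree $d$. Every vertex of $D$ starts a path in $D$ with at least $d$ vertices. This is trivial if $d<2$, and otherwise follows by walking to a cycle of length at least $d$. Some vertex of $D$ has a neighbour on $L$, so $d\le t$. Hence $d_L(v)\le t-d$ for all $v\in D$. Summing gives $\sum_{v\notin L}(t-d_L(v))\ge2e(F-L)$, and therefore
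$$\sum_{v\in L}(2t-d_L(v))+\sum_{v\notin L}(t-d_L(v))\le2(tm-e(F))\le2\beta tm.\tag{4}$$
All terms on the left are nonnegative.

Suppose $m<4t/\gamma$. For small $\beta$, (4) shows that at most $s/2$ vertices of $L$ have $d_L(v)<2t-s/2$. Deleting them from $F[V(L)]$ leaves a core, a contradiction. So $m\ge4t/\gamma$, and $p\le\gamma m/2$.

By (4) again, all but at most $\gamma m$ vertices lie outside $L$ and satisfy $d_L(v)\ge(1-\gamma/4)t$. Fix such a vertex $v$. Let $A$ be its set of neighbours on $L$, and let $A^+$ be the set of their successors. These two sets are disjoint and cover all but at most $\gamma t/2$ vertices of $L$.

Any other $w\notin L$ has at most one neighbour in $A^+$. Indeed, two such neighbours $x_{i+1},x_{j+1}$ with $i<j$ would give the longer path
$$x_1\dots x_i\,v\,x_jx_{j-1}\dots x_{i+1}\,w\,x_{j+1}\dots x_p.$$
So if $d_L(w)\ge(1-\gamma/4)t$, then $w$ has at least $(1-\gamma)t$ neighbours in $A$. ∎

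The next lemma adapts the standard argument that large girth forces dense minors [7, §7.2]. In a multigraph, loops and pairs of parallel edges count as cycles.

**Lemma 7.** Let $\Gamma$ be a connected multigraph of girth greater than $g$, with a spanning tree $T$. Let $M$ be a set of at least $\eta|\Gamma|$ edges outside $T$, where $0<\eta\le1$ and $\eta g\ge400$. Then there is a nonempty family of disjoint subtrees of $\Gamma$, each of diameter at most $g/4$ and each joined by edges of $M$ to at least $2^{\eta g/800}$ of the others. Moreover, some cycle of $\Gamma$ has at least $2^{\eta g/800}$ edges in $M$.

*Proof.* In any connected graph, choose a maximal set of centres at pairwise distance greater than $2h$ and grow a breadth-first forest from them. This partitions the vertices into trees of diameter at most $4h$, each containing the ball of radius $h$ about its centre.

Apply this to $T$ with $h=\lceil3/\eta\rceil\le4/\eta$. Since $|\Gamma|>g>h$, each tree has at least $h$ vertices. So there are at most $|M|/3$ trees. Contract them and keep only the edges of $M$. The result has girth greater than $g/(5h)\ge\eta g/20$, and it has a connected subgraph of minimum degree at least $3$.

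Partition this subgraph in the same way, using $h'=\lfloor\eta g/400\rfloor\ge\eta g/800$. Its girth exceeds $20h'$. So each class induces a tree with at least $2^{h'}$ vertices, and two classes are joined by at most one edge. A class with $N$ vertices sends out at least $3N-2(N-1)=N+2$ edges.

Undoing the contractions gives the required trees, of diameter at most $(4h'+1)(4h+1)\le25hh'\le g/4$. The last assertion holds because a simple graph of minimum degree $d\ge2$ has a cycle longer than $d$. ∎

Applying Lemma 7 with $\eta=1$ to a densest component gives the following.

**Corollary 8.** Let $g\ge400$. A nonempty multigraph with at least twice as many edges as vertices has a cycle of length at most $g$ or at least $2^{g/800}$.

## 4. Graphs without cores

A core contains $C_\ell$ for all $3\le\ell\le3t/2$, so the next proposition implies Theorem 2(a). The general strategy of threading a cycle through many almost complete bipartite graphs also appears in [14].

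**Proposition 9.** A $(t,\kappa)$-free graph $G$ on $n$ vertices with no core has at most $(t-1)(n-1)$ edges.

*Proof.* Take a counterexample with $n$ minimal. Its minimum degree is at least $t$, and $e(G)\ge(t-2)n$.

**Step 1: almost complete bipartite graphs cover most vertices.** Put $\gamma=10^{-4}$, take $\beta<1$ from Lemma 6, and apply Lemma 5 with $\alpha=\beta\gamma/4$. The numbers $t|H_j|-e(H_j)$ are nonnegative and sum to at most $4\alpha tn$. So the $H_j$ with $e(H_j)<(1-\beta)t|H_j|$ have total order at most $\gamma n$.

Apply Lemma 6 to the other $H_j$. We obtain at most $2\gamma n/t$ sets $A_j$, each of size at most $t-1$. All but at most $3\gamma n$ vertices have at least $(1-\gamma)t$ neighbours in $H$ in some $A_j$. Assign each such vertex outside $\bigcup A_j$ to one such index $j$, forming disjoint sets $B_j$. Discard the indices with $|B_j|<10t$. The remaining $B_j$ cover at least $(1-25\gamma)n$ vertices.

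Delete from $A_j$ the vertices adjacent in $H$ to fewer than two thirds of $B_j$. There are at most $3\gamma t$ of them. Now each vertex of $B_j$ has at least $(1-4\gamma)t$ neighbours in $A_j$, and
$$\text{any two vertices of }A_j\text{ have at least }3t\text{ common }H\text{-neighbours in }B_j.\tag{5}$$

A *jump* is a pair of vertices in one set $A_j$. A *pseudocycle* is a cycle made of edges of $G$, each counted with length $1$, and jumps, each counted with length $2$. No pseudocycle has length $2t$, because (5) would let us replace its jumps greedily by paths of length $2$.

If $|A_i\cap A_j|\ge2$, then $|A_i\cup A_j|<t$, since otherwise there is a pseudocycle of $t$ jumps. In that case $|A_i\setminus A_j|\le4\gamma t$.

Choose a maximal set $J$ of indices whose sets $A_j$ pairwise share at most one vertex. For each $i\notin J$, add $B_i$ to some $B_j$ with $j\in J$ and $|A_i\cap A_j|\ge2$. From now on we use only indices in $J$. Property (5) still holds, and every vertex of $B_j$ has at least $(1-8\gamma)t$ neighbours in $A_j$. We also have:

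$(*)$ *No pseudocycle of even length at most $t$ has one jump in $A_i$ and another in $A_j$, where $i\ne j$.*

Indeed, $|A_i\cup A_j|\ge1.9t$. Inserting unused vertices of this union into the two jumps, one at a time, would raise the length to exactly $2t$.

**Step 2: edges leaving the bipartite graphs.** We find $B_j'\subseteq B_j$ with $|B_j'|\ge|B_j|-t$ and an injection
$$\varphi_j:B_j'\to V(G)\setminus(A_j\cup B_j')$$
such that each $b$ is adjacent to $\varphi_j(b)$.

Put $x=t-|A_j|$, so that $1\le x\le4\gamma t$. Suppose $G[B_j]$ has a matching of size $2x$. Extend its edges greedily to disjoint paths of length $3$ with both ends in $A_j$. Join these paths and the remaining vertices of $A_j$ by jumps. This gives a pseudocycle of length $2|A_j|+2x=2t$, which is impossible. Hence deleting at most $4x$ vertices from $B_j$ leaves an independent set $I$.

Take a maximal family of disjoint paths $bwb'$ with $b,b'\in I$ and $w\notin A_j$. It has fewer than $x$ members, since $x$ such paths would give a pseudocycle of length $2t$ in the same way. So the set $Z$ of their middle vertices satisfies $|A_j\cup Z|<t$.

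Let $B_j'$ be $I$ with the ends of these paths removed. By the minimum degree, every $b\in B_j'$ has a neighbour $\varphi_j(b)\notin A_j\cup Z$. This neighbour is outside $I$, and maximality of the family makes $\varphi_j$ injective.

**Step 3: disjoint representatives.** Let $A_j^*$ consist of the vertices of $A_j$ with at least $(1-20\gamma)|B_j'|$ neighbours in $B_j'$. Counting non-edges gives $|A_j^*|\ge|A_j|-0.4t\ge t/2$. We claim that there are pairwise disjoint pairs $\{a_j,a_j'\}\subseteq A_j^*$.

Otherwise, by Hall's theorem, some $q$ of the sets $A_j^*$ have a union of size less than $2q$. Their incidence graph has fewer than $3q$ vertices and at least $qt/2$ edges. By $(*)$ its girth exceeds $t$. By Corollary 8 it has a cycle of length at least $2^{t/800}>2\kappa$. Use (5) to replace each index $j$ on this cycle by a vertex of $B_j$. This gives an equally long cycle in $H$, a contradiction.

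**Step 4: an auxiliary multigraph.** Let $B_j''$ be the common neighbourhood of $a_j$ and $a_j'$ in $B_j'$. Then $\sum_j|B_j''|\ge(1-70\gamma)n$. Let $X_j$ be the complete bipartite graph between $\{a_j,a_j'\}$ and $B_j''$. These graphs are disjoint. Call them, and the single vertices outside them, *nodes*. Every node contains a vertex outside $\bigcup B_j''$, so there are at most $70\gamma n$ nodes.

Give each node one of its two proper 2-colourings at random. Independently label each vertex *tail* or *head* at random. For $b\in B_j''$, keep the edge $b\varphi_j(b)$ if $b$ is a tail, $\varphi_j(b)$ is a head, and their colours differ. This has probability $1/8$, so some outcome keeps at least $n/9$ edges. They form a loopless multigraph $\Lambda$ on the nodes with $e(\Lambda)\ge2|\Lambda|$. Each tail is incident with at most one kept edge.

A cycle of length $m$ in $\Lambda$ lifts to cycles of $G$ by choosing paths inside its nodes. All these lifts are properly 2-coloured, and so have even length. At least $m/2$ of the nodes contain the tail of an edge of the cycle. Such a node $X_j$ is entered and left at distinct vertices, at least one of them in $B_j''$. These two vertices are joined in $X_j$ by paths of lengths $1$ and $3$, or of lengths $2$ and $4$. Thus $G$ has at least $m/2$ consecutive even cycle lengths, and so $m<2\kappa$.

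Corollary 8 now gives a cycle of $\Lambda$ of length $m\le t/5$. At least two of its nodes are entered and left at distinct vertices. This is clear if its tails lie in at least two nodes. Otherwise $m=2$ and both tails lie in one $B_j''$, and then the heads are distinct because $\varphi_j$ is injective.

In each such node $X_j$, choose a path of length at most $4$ containing a subpath $a_jba_j'$. The resulting lift has even length at most $5m\le t$. Replacing two of these subpaths by jumps contradicts $(*)$. ∎

## 5. Decomposing a graph around its cores

An *ear* of a subgraph $P$ is a path with distinct ends in $P$ and with no edge or interior vertex in $P$.

**Lemma 10.** Let $G$ be $C_{2t}$-free and let $Q\subseteq G$ be a core. Let $P\supseteq Q$ be maximal among the 2-connected subgraphs of $G$ with no cycle of length at least $2t$.

1. Every cycle of $P$ with at most one vertex in $Q$ has length at most $2s$.
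2. The diameter of $P$ is at most $2s$. Any two vertices of $P$ are joined in $P$ by paths of two consecutive lengths.
3. $P$ has no ear of length at most $t$ in $G$.

*Proof.* A *$Q$-path* is an ear of $Q$ of length at least $2$. Call it *short* if its length is at most $s$. By Williamson's theorem, a $Q$-path of length in $(s,2t-2]$ could be completed inside $Q$ to a $C_{2t}$. So every $Q$-path in $G$ is short or has length at least $2t-1$. In particular, every $Q$-path in $P$ is short.

We use the following consequence of Menger's theorem.

$(\dagger)$ *If a 2-connected graph contains $Q$ and a cycle $D$ with at most one vertex in $Q$, then it has a $Q$-path containing at least half the edges of $D$.*

To see this, take two disjoint paths from $D$ to $Q$, one of them trivial if $D$ meets $Q$, and use the longer arc of $D$.

Part 1 follows from $(\dagger)$. Every vertex of $P-Q$ lies on a $Q$-path in $P$, so $P$ has diameter at most $s+2$. Any two vertices of $P$ can be joined to $Q$ by disjoint paths, whose ends are joined in $Q$ by paths of lengths $2$ and $3$. This proves part 2.

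For part 3, suppose $R$ is an ear of length at most $t$, with ends $u,v$. The graph $P'=P\cup R$ is 2-connected.

*Claim: every $Q$-path in $P'$ is short.*

Suppose $S\subseteq P'$ is a $Q$-path of length at least $2t-1$. It properly contains $R$, so $u$ and $v$ are not both in $Q$. For each of $u,v$ outside $Q$, add to $Q$ a short $Q$-path of $P$ through that vertex. The resulting graph is 2-connected, so it has two disjoint paths from $\{u,v\}$ to $Q$, of total length at most $2s$. Together with $R$ they form a $Q$-path $E$ of length at most $t+2s$. Hence $E$ is short.

Contract $V(Q)$ to one vertex in $P$, deleting loops and keeping parallel edges. A cycle of the resulting multigraph $\widehat P$ comes from a $Q$-path or from a cycle with at most one vertex in $Q$. So it has length at most $2s$. Removing $R$ from $E$ and from $S$ gives two $u$–$v$ paths in $\widehat P$, of lengths at most $s$ and at least $t-1$.

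We can transform the first path into the second as follows. From the first point where they diverge, follow the second path until it next meets the current path, and substitute this segment. Each step lengthens the common initial segment. The old and new segments form a cycle, so each step changes the length by at most $2s$.

Consequently $\widehat P$ has a $u$–$v$ path of length in $(2s,4s]$. Adding $R$ and undoing the contraction gives a $Q$-path, or a cycle with at most one vertex in $Q$, of length in $(2s,5s]$. No $Q$-path has such a length, so we obtain a cycle $D\supseteq R$. The graph $Q\cup E\cup D$ is 2-connected. By $(\dagger)$ it has a $Q$-path of length in $(s,6s]$. This contradiction proves the claim.

By maximality of $P$, the graph $P'$ has a cycle of length at least $2t$. By the claim and $(\dagger)$, this cycle has at least two vertices in $Q$. Put $x=2t-|Q|<s$. The cycle has at least $x$ vertices outside $Q$, and they lie on short $Q$-paths contained in the cycle.

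Choose a minimal family of these $Q$-paths having a total of $y\ge x$ interior vertices. It has at most $x$ members, and $y\le2s$. Its union is a proper subgraph of the cycle, and so is a disjoint union of paths with ends in $Q$. Join them into one path using unused common neighbours in $Q$. This path has both ends in $Q$, at most $3s$ vertices in $Q$, and $y$ vertices outside $Q$.

Delete its interior vertices from $Q$ and apply Williamson's theorem. This closes the path into cycles of every length from $5s+2$ to $|Q|+y\ge2t$. One of them is a $C_{2t}$, a contradiction. ∎

Define the *deficiency* of a graph $P$ by
$$\lambda(P)=(t-\tfrac12)(|P|-1)-e(P).$$
Call $P$ **tight** if it is obtained from $K_{2t-1}$ by deleting fewer than $t/2$ edges. In that case $\lambda(P)$ is the number of deleted edges. By Williamson's theorem, any two vertices of a tight graph are joined by paths of all lengths $2,\dots,2t-2$.

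**Lemma 11.** The edges of a $(t,\kappa)$-free graph $G$ can be partitioned into connected subgraphs, called *parts*, some of which are called *cells*, with the following properties.

* **(P1)** Every cycle of length at most $t$ lies in one part.
* **(P2)** The parts that are not cells are pairwise vertex-disjoint.
* **(P3)** Each cell has at most $t^4$ vertices, at most $t^4$ edges, and diameter at most $2s$. Any two of its vertices are joined in it by paths of two consecutive lengths.
* **(P4)** Each part $P$ is tight or satisfies $\lambda(P)\ge(t+|P|)/10$.

*Proof.* While the remaining graph has a core $Q_i$, extend it within that graph to a subgraph $P_i$ as in Lemma 10, and remove $E(P_i)$. Let $G_0$ be the final graph, which has no core.

Every cycle of length at most $t$ lies in $G_0$ or in a single $P_i$. Otherwise it would contain an ear of the first $P_i$ with which it shares an edge, contrary to Lemma 10(3).

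The cells are the $P_i$ with at most $t^4$ edges. Call the other $P_i$ *large*. The remaining parts are the nontrivial components of the union of $G_0$ and the large $P_i$. Properties (P1)–(P3) follow.

For (P4), first let $P$ be a cell of order $m$, so that $m>2t-s$. If $m=2t-1$, then $P$ is tight or $\lambda(P)\ge t/2$. Otherwise $e(P)\le(t-1)(m-1)$. This is trivial for $m\le2t-2$ and follows from Kopylov's theorem for $m\ge2t$. So $\lambda(P)\ge(m-1)/2$, which suffices.

Now let $P$ be another part, of order $m$. If $m\le t$, then
$$\lambda(P)\ge(m-1)(2t-1-m)/2\ge(t-1)/2,$$
which suffices.

Suppose $m>t$. By (3), $P$ contains at most $2m/t^3$ large $P_i$. From each of them delete its edges inside $V(Q_i)$. This deletes at most $4m/t$ edges in total.

We claim that no core $Q'$ remains in $P$. Any two edges of a core lie on a common cycle of length at most $6$, so $Q'$ would lie in one large $P_i$. The set $V(Q')\cap V(Q_i)$ is then independent in $Q'$, and so has at most $s$ vertices. Thus $Q'-V(Q_i)$ has a cycle of length at least $t$, contrary to Lemma 10(1).

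Proposition 9 now gives $\lambda(P)\ge(m-1)/2-4m/t\ge(t+m)/10$. ∎

The *cycle rank* of a connected graph $\Gamma$ is $e(\Gamma)-|\Gamma|+1$. Put
$$\eta=\frac{12000\log\kappa}{t}.$$
By the choice of $\delta$, we may assume $\eta\le1/1000$.

**Lemma 12.** Let $G$ be partitioned as in Lemma 11. Let $\Gamma\subseteq G$ be connected, and suppose that no cycle of $\Gamma$ lies in one part. Then the cycle rank of $\Gamma$ is at most $\eta|\Gamma|$.

*Proof.* We first show:

$(\ddagger)$ *If $X,Y\subseteq G$ are disjoint trees of diameter at most $t/4$, then at most one cell meets both.*

Otherwise two cells contain $X$–$Y$ paths $S$ and $S'$, each of length at most $2s$ and with interior outside $X\cup Y$. These paths are edge-disjoint. If their interiors are disjoint, close them into a cycle through $X$ and $Y$. If not, follow $S$ from $X$ to its first interior vertex on $S'$, return along $S'$, and close the cycle in $X$. In both cases the cycle has length at most $t$ and uses edges of both cells, contrary to (P1). This proves $(\ddagger)$. In particular, two cells share at most one vertex.

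Suppose the lemma fails. By (P1), $\Gamma$ has girth greater than $t$. By (P2), its edges outside cells form a forest. Extend this forest to a spanning tree and let $M$ be the set of remaining edges. Lemma 7 gives a family $\mathcal X$ of disjoint trees of diameter at most $t/4$, each joined by cell edges to at least $2^{\eta t/800}\ge\kappa^{10}$ of the others.

Call these trees, and the single vertices of $G$ outside them, *nodes*. For a cell $P$, let $[P]$ be the set of nodes that it meets. Then $|[P]|\le t^4$, and $(\ddagger)$ gives $|[P]\cap[P']|\le1$ for distinct cells.

Choose a longest sequence $X_0,P_1,X_1,\dots,P_m,X_m$ of distinct trees of $\mathcal X$ and distinct cells such that
$$X_{i-1},X_i\in[P_i],\qquad [P_i]\cap[P_j]=\varnothing\ \text{ whenever }|i-j|\ge2.$$
At least $\kappa^{10}/t^4-1>2\kappa t^4$ cells $P\ne P_m$ meet $X_m$ and another tree of $\mathcal X$. By maximality, each such $[P]$ meets some $[P_i]$ with $i<m$. The sets $[P]\setminus\{X_m\}$ are pairwise disjoint, and $X_m\notin[P_i]$ for $i<m$. So for one of these cells $P$, the largest $i<m$ with $[P]\cap[P_i]\neq\varnothing$ satisfies $i\le m-2\kappa$.

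In the cyclic sequence $P_i,\dots,P_m,P$, consecutive cells meet exactly one common node, and other pairs meet none. In each common node, take a shortest path between the two cells. If the cells share a vertex, this path is that vertex.

Each cell now has two distinct attachment vertices. Any choice of a path between them in each cell completes a cycle of $G$. By (P3), $G$ has more than $2\kappa$ consecutive cycle lengths, a contradiction. ∎

## 6. Proof of Theorem 2(b) and (c)

Let $G$ be a counterexample to (b) or to (c), including the equality statement, with $n$ minimal. Then $e(G)\ge(t-\frac12)(n-1)$. Deleting a vertex of degree at most $t-1$ would give a smaller counterexample. If $G$ were not 2-connected, one of its blocks would be a smaller counterexample. So $G$ is 2-connected and has minimum degree at least $t$.

Partition $G$ as in Lemma 11 and put $r=\sum_P(|P|-1)-(n-1)$. Then
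$$0\le e(G)-(t-\tfrac12)(n-1)=(t-\tfrac12)r-\sum_P\lambda(P).\tag{6}$$
If there is only one part, then $r=0$, and (P4) gives $G=K_{2t-1}$. This is not a counterexample, so there are at least two parts.

A *terminal* is a vertex $v$ lying in $\mu(v)\ge2$ parts. Let $\tau(P)$ be the number of terminals in $P$. By 2-connectivity, $\tau(P)\ge2$. The number $r$ is the cycle rank of the incidence graph of parts and terminals, so
$$2r-2=\sum_P(\tau(P)-2)+\sum_{v\text{ terminal}}(\mu(v)-2).\tag{7}$$
In particular $r\ge1$.

A *link* is a tight part with exactly two terminals. Call all other parts *special*. By (6) and (P4), the sum of $1+|P|/t$ over the non-tight parts is at most $10r$. By (7), at most $2r$ special parts are tight. So the sum of $1+|P|/t$ over all special parts is at most $16r$. Using (7) again,
$$\sum_{P\text{ special}}\bigl(\tau(P)+|P|/t\bigr)\le34r.\tag{8}$$

**A small skeleton.** Each special part $P$ contains a tree $T_P$ through all its terminals with at most $5(\tau(P)+|P|/t)$ edges. To see this, choose a maximal set of non-terminals at pairwise distance at least $3$ in $P$. Their neighbourhoods in $P$ are disjoint and have size at least $t$, so there are at most $|P|/t$ of them. Add the terminals to form a set $U$. Every vertex of $P$ is within distance $2$ of $U$. Hence $U$ can be connected by $|U|-1$ paths of length at most $5$.

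For a link $P$, let $T_P$ be a path of length $2$ between its terminals.

The graph $\Gamma=\bigcup_PT_P$ is connected, has cycle rank $r$, and has no cycle inside a part. By (8), the trees of the special parts have at most $170r$ edges in total, and hence at most $340r$ vertices. There are at most $n/t$ links, since each has $2t-3$ non-terminals.

**Proof of (b).** We have $|\Gamma|\le e(\Gamma)\le170r+2n/t$. Lemma 12 gives $r\le\eta(170r+2n/t)$, and so $r\le4\eta n/t$. By (6),
$$e(G)-(t-\tfrac12)(n-1)\le tr\le4\eta n\le8\eta(n-1).$$
Thus (b) holds with $C=96000$.

**Proof of (c).** Suppose a cycle of $\Gamma$ passes through $m$ links and has $h$ other edges. A link meets the other parts only at its two terminals, so we may reroute independently inside each link. Hence
$$G\text{ has cycles of all lengths from }h+2m\text{ to }h+(2t-2)m.\tag{9}$$

Form a multigraph $\Gamma'$ from $\Gamma$ by suppressing every vertex of degree $2$ whose two edges both belong to links. If this would suppress every vertex, keep one terminal. Call the new edges *chains*. Each chain represents one or more whole links.

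The cycle rank of $\Gamma'$ is $r$. With at most one exception, each of its vertices lies in the tree of a special part or has $\mu(v)\ge3$. By (7), $|\Gamma'|\le350r$. Put $g=\varepsilon t/10$.

*Case 1: $\Gamma'$ has a cycle of length at most $g$.* The corresponding cycle of $\Gamma$ has $h\le g$. By (P1), $h+2m>t$, so $m\ge2$ and the upper end of (9) exceeds $2t$. Since $G$ has no $C_{2t}$, the lower end also exceeds $2t$. Thus $m\ge t-g/2$. By (9), $G$ has more than
$$(2t-4)(t-g/2)>(2-\varepsilon)t^2$$
consecutive cycle lengths, a contradiction.

*Case 2: $\Gamma'$ has girth greater than $g$.* Let $\Gamma_0$ be the union of the trees of the special parts. By Lemma 12, the cycle ranks of its components sum to at most $340\eta r\le r/2$. Extend a maximal spanning forest of $\Gamma_0$ to a spanning tree of $\Gamma'$. At least $r/2\ge|\Gamma'|/700$ of the edges outside this tree are chains.

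Apply Lemma 7 to these chains. It gives a cycle through at least $2^{g/560000}$ chains, and this number is at least $2t$ when $t\ge t_0(\varepsilon)$. By (9), $G$ has more than $2t(2t-4)>2t^2$ consecutive cycle lengths. This contradiction completes the proof. ∎
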